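# Optimality of Orthogonal/Vector Approximate Message-Passing Among Estimators of Sublinear Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $N$-dimensional signal with independent and identically distributed (i.i.d.) elements is observed by finitely many nodes through generalized linear measurements. The sensing matrices are orthogonally invariant, and their spectra, dimensions, and output channels may differ between nodes. This paper proves that the state evolution of orthogonal/vector approximate message-passing (OAMP/VAMP) gives a converse for all estimators that are polynomials of degree $o(N)$ in the singular vectors, with arbitrary dependence on the measurements and singular values. No such estimator has asymptotic mean-square error below that of a stable fixed point. Uniqueness of the fixed point is not assumed, so the converse covers the conjectured hard phase. For linear measurements, it follows that no polynomial of degree $o(N)$ outperforms Bayes-optimal OAMP/VAMP, for every finite-variance prior, every limiting spectrum, and all but countably many noise levels. The proof realizes the Onsager correction as an operator on polynomials over the orthogonal group and proceeds by induction on the degree.

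## I. Introduction

### A. Background

Approximate message-passing (AMP) [1], [2] and generalized AMP (GAMP) [3] have mean-square errors (MSEs) that are described asymptotically by a recursion called state evolution. Takeuchi [4] showed that GAMP can be decentralized over a tree network without changing the fixed points of this recursion, provided that the nodes are homogeneous. His algorithm is therefore Bayes-optimal under two conditions: the sensing matrices are i.i.d. Gaussian, and the fixed point is unique.

For centralized estimation, OAMP/VAMP [5]–[7] and its generalization to nonlinear channels [8], [9] replace Gaussian matrices by orthogonally invariant matrices of arbitrary spectrum.

The uniqueness condition is more fundamental. With several fixed points, message-passing stops at the worst stable one, while the Bayes estimator may be far better [10]. No efficient noise-robust algorithm is believed to close this gap [11]. If that is right, state evolution gives the limit of efficient estimation, whether centralized or decentralized.

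A standard rigorous test of such a belief is a lower bound against low-degree polynomials [12], [13]. Logarithmic degree serves as a proxy for polynomial time, and degree $o(N)$ as a proxy for subexponential time. This paper proves the lower bound for orthogonally invariant measurements.

### B. Contributions

The main contribution (Theorem 1) is a converse. Every point that the state evolution map sends strictly below itself bounds the performance of all estimators of degree $\eta N$, for some $\eta>0$. The prior needs only a finite variance, and each channel only a finite mutual information. The estimators see the data of all nodes, so the bound applies to decentralized protocols of that degree on any network. Corollaries 1–3 give the consequences for OAMP/VAMP and for decentralized GAMP.

The second contribution (Theorem 2) is the underlying finite-dimensional inequality, which holds for any finite system of Haar-orthogonal constraints. Its proof has three steps.

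1. A first-order differential operator splits every polynomial vector into a *field-like* part and a *site-like* part. The Haar matrix maps a field-like vector to a site-like vector of lower degree.
2. If field-like vectors have a bounded signal-to-noise ratio (SNR), then polynomials learn no more about a small block of coordinates than a Gaussian channel of that SNR reveals.
3. This comparison bounds the SNR of site-like vectors by the extrinsic SNR of OAMP/VAMP, which closes an induction on the degree.

### C. Related Work

Montanari and Wein [14] proved that constant-degree polynomials cannot outperform AMP in the spiked Wigner model. Building on the duality method of Sohn and Wein [15], Li [16] reached degree $o(N^{1/60})$. Fu, Jones, Sohn, and Wein [17] reached degree $o(N)$ under a stability condition. These are the closest results. They expand polynomials in independent Gaussian entries, which a Haar matrix does not have.

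Other optimality results concern narrower classes: first-order methods for Gaussian designs [18], long-memory message-passing [19], iterative algorithms for spiked matrices with invariant noise [20], and convex estimators [21]. To the best of the author's knowledge, no sharp low-degree converse was known for general orthogonally invariant measurements, even at constant degree.

Several ingredients of the proof are borrowed. Site-like vectors are an algebraic version of the divergence-free denoisers of Ma and Ping [5]. The operator defining them is essentially a Jucys–Murphy element for the orthogonal group [22]. Step 2 is an inequality of Bhattacharyya type [23], written in Bargmann's space [24]. Adding weak side information and revealing a few coordinates are familiar devices in Bayesian inference; see, e.g., [25].

### D. Organization

Section II presents the measurement model. Section III defines the estimators and the state evolution. Section IV states the main results, and Section V concludes. The two theorems are proved in the appendices.

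### E. Notation

The Euclidean norm is $|\cdot|$, and $e_i$ is a standard basis vector. For a random array, $\|\cdot\|^2$ is the expected sum of its squared elements, and $\langle\cdot,\cdot\rangle$ is the associated inner product. Inequalities between vectors are element-wise. MMSE stands for minimum MSE.

## II. Measurement Model

Node $l\in\{1,\ldots,L\}$ observes

$$
y[l]=g[l](z[l],w[l]),\qquad z[l]=A[l]x\in\mathbb R^{M[l]}. \tag{1}
$$

The measurable function $g[l]$ acts element-wise, and $w[l]$ has i.i.d. elements. The signal, matrices, and noise vectors are independent. The number $L$ is fixed and $M[l]/N\to\delta_l\in(0,\infty)$.

**Assumption 1.** The elements of $x\in\mathbb R^N$ are i.i.d. copies of a nonconstant $X$ with $\mathbb E[X^2]=1$.

**Assumption 2.** In the singular-value decomposition $A[l]=U[l]\Sigma[l]V[l]^{\mathrm T}$, the three factors are independent, and $U[l]$ and $V[l]$ are Haar orthogonal. The empirical law of the $N$ eigenvalues of $A[l]^{\mathrm T}A[l]$ converges in probability, weakly and in first moment, to the law of some $\Lambda_l$ with $\mathbb E[\Lambda_l]=\delta_l$.

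**Assumption 3.** If $Y_l$ is the output of channel $l$ for input $Z\sim\mathcal N(0,1)$, then $I(Z;Y_l)<\infty$.

The values of $\mathbb E[X^2]$ and $\mathbb E[\Lambda_l]$ are normalizations. Assumption 3 covers additive Gaussian noise, noisy clipping, phase retrieval with Gaussian noise, and all finite quantizers, including noiseless ones.

## III. Estimators and State Evolution

### A. Polynomial Estimators

**Definition 1.** An estimator $f\in\mathbb R^N$ has degree at most $D$ if each element is a polynomial of total degree at most $D$ in the elements of $\{U[l],V[l]\}$. Its coefficients may be arbitrary measurable functions of $\{y[l],\Sigma[l]\}$. The infimum of $N^{-1}\mathbb E|f-x|^2$ over such estimators is denoted by $\mathrm{MMSE}_{\le D}$.

This class contains every polynomial of degree $D$ in $\{A[l],y[l]\}$. A linear MMSE filter costs only constant degree. Hence OAMP/VAMP with polynomial denoisers of fixed degree and deterministic Onsager coefficients has degree $o(N)$ for up to a small multiple of $\log N$ iterations.

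### B. State Evolution

Associate four *ports* $(l,1),\ldots,(l,4)$ with the vectors

$$
x,\qquad s[l]=V[l]^{\mathrm T}x,\qquad t[l]=\Sigma[l]s[l],\qquad z[l]=U[l]t[l]. \tag{2}
$$

The Haar matrices pair $(l,1)$ with $(l,2)$, and $(l,3)$ with $(l,4)$. Write $\bar\alpha$ for the partner of port $\alpha$, and $\gamma_\alpha\ge0$ for the SNR of the message arriving at $\alpha$. With an independent $G\sim\mathcal N(0,1)$, let $\mathrm{mmse}(u)=\mathbb E[\operatorname{Var}(X\mid\sqrt uX+G)]$ and

$$
\begin{aligned}
m_{l,1}(\gamma)&=m(\gamma):=\mathrm{mmse}\Big(\sum_{l'}\gamma_{l',1}\Big),&
m_{l,2}(\gamma)&=\mathbb E\Big[\frac1{1+\gamma_{l,2}+\gamma_{l,3}\Lambda_l}\Big],\\
m_{l,4}(\gamma)&=\mathbb E[\operatorname{Var}(Z\mid Y_l,\sqrt{\gamma_{l,4}}Z+G)],&
m_{l,3}(\gamma)&=\frac1{\delta_l}\mathbb E\Big[\frac{\Lambda_l}{1+\gamma_{l,2}+\gamma_{l,3}\Lambda_l}\Big].
\end{aligned}
$$

The state evolution map is

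$$
\Phi_{\bar\alpha}(\gamma)=\frac1{m_\alpha(\gamma)}-\gamma_\alpha-1. \tag{3}
$$

It is continuous, and it is nonnegative because $m_\alpha\le1/(1+\gamma_\alpha)$. It is also nondecreasing: $-\partial m_\alpha/\partial\gamma_\alpha$ is the mean squared posterior variance [27], which is at least $m_\alpha^2$. Iteration from $\gamma=0$ thus increases to the least fixed point, if a finite one exists.

For $L=1$, (3) is a reparametrization of the state evolution of Bayes-optimal generalized VAMP, whose MSE is $m(\gamma)$. Under regularity conditions on the denoisers, the algorithm follows this recursion; see [6], [7] for linear measurements and [8], [9] for general channels. The converse below does not use these results.

## IV. Main Results

### A. General Converse

**Theorem 1.** Suppose that Assumptions 1–3 hold and that $\gamma^\circ\in(0,\infty)^{4L}$ satisfies $\Phi(\gamma^\circ)<\gamma^\circ$. Then there is $\eta>0$ such that

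$$
\liminf_{N\to\infty}\mathrm{MMSE}_{\le\eta N}\ge m(\gamma^\circ). \tag{4}
$$

Moreover, there are events $\mathcal E_N$ with probability tending to one such that every $f$ of degree at most $\eta N$ satisfies

$$
\mathbb E\Big[1_{\mathcal E_N}\frac{(x\cdot f)^2}{|x|^2}\Big]\le(1-m(\gamma^\circ))\,\mathbb E[1_{\mathcal E_N}|f|^2]. \tag{5}
$$

*Proof:* See Appendix A. ∎

The bound (5) remains informative when the sign of $x$ cannot be identified, as in phase retrieval.

**Corollary 1.** Let $\gamma^*$ be a fixed point at which $\Phi$ is differentiable (one-sidedly on the boundary), with a Jacobian of spectral radius less than one. For every $D=o(N)$,

$$
\liminf_{N\to\infty}\mathrm{MMSE}_{\le D}\ge m(\gamma^*).
$$

*Proof:* The Jacobian $J$ is nonnegative, so $u=(I-J)^{-1}\mathbf 1$ is positive. Since $\Phi(\gamma^*+\tau u)=\gamma^*+\tau u-\tau\mathbf 1+o(\tau)$, Theorem 1 applies to $\gamma^*+\tau u$. Let $\tau\downarrow0$. ∎

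### B. Linear Measurements

Let $y[l]=A[l]x+w[l]$ with Gaussian noise of variance $\sigma^2>0$. Then $\Phi_{l,3}=\sigma^{-2}$. For $L=1$ and $\tau=1+\gamma_2$, (3) becomes the OAMP/VAMP recursion

$$
\gamma_1\leftarrow\frac1{\mathbb E[(\tau+\Lambda/\sigma^2)^{-1}]}-\tau,\qquad
\tau\leftarrow\frac1{\mathrm{mmse}(\gamma_1)}-\gamma_1 .
$$

Jensen's inequality gives $\Phi_{l,1}\le\delta_l\gamma_{l,3}$, so the least fixed point is finite. Denote its MSE by $m^*(\sigma^2)$.

**Corollary 2.** Under Assumptions 1 and 2, for all but countably many $\sigma^2$ and every $D=o(N)$,

$$
\liminf_{N\to\infty}\mathrm{MMSE}_{\le D}\ge m^*(\sigma^2).
$$

For polynomials in $\{A[l],y[l]\}$, right-orthogonal invariance suffices in Assumption 2.

*Proof:* Take the least fixed point for some $\sigma'<\sigma$. Lower each $\gamma_{l,3}$ to a value in $(\sigma^{-2},\sigma'^{-2})$, which strictly lowers $\Phi_{l,1}$. Then raise each $\gamma_{l,2}$ slightly and take each $\gamma_{l,4}$ large. The result satisfies $\Phi(\gamma)<\gamma$ at noise level $\sigma$, so Theorem 1 gives the lower bound $m^*(\sigma'^2)$. Let $\sigma'\uparrow\sigma$. The monotone function $m^*$ has only countably many discontinuities.

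For the last claim, condition on the left singular vectors. The estimator is then a polynomial in $\{V[l],U[l]^{\mathrm T}y[l]\}$. The joint law of these variables and $x$ is unchanged if the $U[l]$ are replaced by Haar matrices. ∎

### C. Gaussian Matrices

For i.i.d. $\mathcal N(0,1/N)$ elements, the GAMP state evolution for the MSE is

$$
v\mapsto\phi(v)=\mathrm{mmse}\Big(\sum_l\delta_l\frac{v-m_{l,4}}{v^2}\Big),\qquad \gamma_{l,4}=\frac1v-1 .
$$

**Corollary 3.** If $\phi(v)>v$ for some $v\in(0,1)$, then $\liminf\mathrm{MMSE}_{\le D}\ge v$ for every $D=o(N)$.

*Proof:* Take $\gamma_{l,3}$ slightly above $\Phi_{l,3}=1/m_{l,4}-1/v$. Set $\gamma_{l,1}=\delta_l\gamma_{l,3}/(1+v\gamma_{l,3})$ and $\gamma_{l,2}=1/v-\gamma_{l,1}-1$. The hypothesis gives $\Phi_{l,2}<\gamma_{l,2}$. The Marchenko–Pastur equation gives $m_{l,2}=v$ and $m_{l,3}=v/(1+v\gamma_{l,3})$, so $\Phi_{l,1}=\gamma_{l,1}$ and $\Phi_{l,4}=\gamma_{l,4}$. Raise $\gamma_{l,1}$ and $\gamma_{l,4}$ slightly and apply Theorem 1. ∎

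Under the hypotheses of [4, Theorems 3 and 5], the MSE of decentralized GAMP converges to a fixed point of $\phi$. If the largest fixed point is attracting from below, no centralized estimator of degree $o(N)$ outperforms that algorithm, however many fixed points there are.

## V. Conclusions

This paper has shown that stable fixed points of the OAMP/VAMP state evolution limit all estimators of sublinear degree, for arbitrary spectra and heterogeneous nonlinear measurements.

The result is a converse for polynomial estimators. It is evidence for computational hardness, not a lower bound against all efficient algorithms. Achievability is taken from the literature and is not proved here for several nodes with both nonlinear channels and non-Gaussian matrices. Noiseless channels with continuous outputs are excluded by Assumption 3.

## Appendix A: Proof of Theorem 1

### A. Block Model

**Definition 2.** Consider a finite set of ports, paired as $\{\alpha,\bar\alpha\}$, with dimensions $N_\alpha=N_{\bar\alpha}\in[N/C_0,C_0N]$. The coordinates of all ports are partitioned into *blocks* of at most $K$ coordinates. No block meets both ports of a pair. The following variables form a *block model*.

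- The random vectors $x_\alpha\in\mathbb R^{N_\alpha}$ satisfy $|x_\alpha|^2=N_\alpha$. Their restrictions $x_B$ to the blocks are independent. The part of $x_B$ in each port has a deterministic norm.
- Given $x=\{x_\alpha\}$, the matrices $O_\alpha=O_{\bar\alpha}^{\mathrm T}$ are independent over pairs, and Haar conditioned on $O_\alpha x_\alpha=x_{\bar\alpha}$.
- The side information is $S_\alpha=\sqrt h\,x_\alpha+G_\alpha$, with independent standard Gaussian $G_\alpha$.

Put $\theta_\alpha=x_\alpha/\sqrt{N_\alpha}$. Let $\mathcal V_d$ be the space of functions spanned by the monomials in $(O,S)$ with $2\deg_O+\deg_S\le d$. Let $\mu_\alpha(\gamma)$ be the per-coordinate MMSE of $x_\alpha$ when each port $\beta$ is observed through a Gaussian channel of SNR $\gamma_\beta$ and nothing else is observed.

**Theorem 2.** Fix the ports, $C_0$, $\xi>0$, and numbers $0<\kappa_\alpha<\gamma_\alpha$ and $0<\underline m_\alpha\le1/(1+\gamma_\alpha)$ such that

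$$
1/\underline m_\alpha-\gamma_\alpha-1<\kappa_{\bar\alpha}. \tag{6}
$$

There is $\varsigma>0$ such that, for all $h>0$, $K$, and $\rho$, some $\eta>0$ has the following property. Suppose that, for every $\alpha$,

- (a) $\mu_\alpha(\gamma+h\mathbf 1)\ge\underline m_\alpha$;
- (b) the *heavy* blocks, those with $|x_B|>\rho$, contain at most a fraction $\varsigma$ of the coordinates and of the squared norm of $x_\alpha$.

Then, for $1\le D\le\eta N$ and $p\in\mathcal V_D^{N_\alpha}$,

$$
\|\theta_\alpha\cdot p\|^2\le(1-\underline m_\alpha+\xi)\|p\|^2 .
$$

*Proof:* See Appendix B. ∎

### B. Reduction to the Block Model

Choose $\Phi(\gamma^\circ)<\kappa<\gamma<\gamma''<\gamma'<\gamma^\circ$ and put $\underline m_\alpha=m_\alpha(\gamma')-\xi$. If $\gamma$ is close to $\gamma^\circ$ and $\xi$ is small, then (6) holds. Since $\mathrm{mmse}$ is strictly decreasing, we may also assume $m(\gamma')-2\xi\ge m(\gamma^\circ)$. Fix $h>0$ with $\gamma+h\mathbf 1<\gamma''$, and condition on the singular values.

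Divide the indices into consecutive groups of $k$. Each group defines blocks of three types:

- a signal block, containing the $L$ copies of its elements of $x$;
- for each $l$, a spectral block, containing its elements of $s[l]$ and $t[l]$;
- for each $l$, a measurement block, containing its elements of $z[l]$.

Let $Q_B$ list the squared norms of block $B$ in its ports. Let $\mathcal G$ be generated by all $Q_B$, the measurements, and the singular values.

Given $x$, the vector $s[l]$ is uniform on the sphere of radius $|x|$. Given $t[l]$, the vector $z[l]$ is uniform on the sphere of radius $|t[l]|$. Hence the blocks are independent given $\mathcal G$. After normalization, the vectors (2) and the Haar matrices form a block model. The conditional law of each block, given its own norms and measurements, is the same as in the *ideal model*, where $s[l]$ and $z[l]$ are independent standard Gaussian vectors.

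*The norms reveal little.* In the ideal model, let $\Xi_B$ be the Gaussian observations of a block at bounded SNRs, and let $y_B$ be its measurements, if any. We claim that the average of $I(Q_B;\Xi_B\mid y_B)$ over the blocks is $o(k)$, uniformly in large $N$.

For a signal block, $Q_B$ is a function of the multiset of its elements. Quantize them with a $q$-level quantizer, obtaining $x'_B$. Given its type, $x'_B$ is independent of the multiset. Thus

$$
I(Q_B;\Xi_B)\le q\log(k+1)+I(x_B;\Xi_B\mid x'_B)\le q\log(k+1)+Ck\,\mathbb E[(X-X')^2].
$$

The last expectation can be made arbitrarily small.

For a measurement block, let $z'=(z_2,\ldots,z_k)$. Then

$$
I(Q_B;\Xi_B,y_B)\le I(Q_B;z')+I(z_1;\Xi_1,y_1).
$$

The first term is the differential entropy of $Q_B$ minus that of $z_1^2$, which is $O(\log k)$. The second is finite by Assumption 3.

For a spectral block, $Q_B=(\sum s_i^2,\sum\lambda_is_i^2)$, where the $\lambda_i$ are eigenvalues. If they are all equal, use the preceding argument. Otherwise, $Q_B$ is equivalent to $(\sum w_is_i^2,\sum(1-w_i)s_i^2)$, with all $w_i\in[0,1]$, $w_{i_1}=1$, and $w_{i_2}=0$. The same argument, leaving out $s_{i_1}$ and $s_{i_2}$, gives the bound $C\log k+C\log(1+\sum\lambda_i)$. Its average is $O(\log k)$ by Jensen's inequality. This proves the claim.

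Now use the SNRs $u\gamma''$ for $u\in[1,u_0]$, where $u_0>1$ and $u_0\gamma''\le\gamma'$. By the I-MMSE identity [26], the $u$-derivative of $I(Q_B;\Xi_B\mid y_B)$ is half the SNR-weighted reduction in MMSE caused by revealing $Q_B$. Integrate over $u$ and use monotonicity of the MMSE. For large $k$ and $N$, the ideal per-coordinate MMSE at $\gamma''$, with the norms revealed, is at least $m_\alpha(\gamma')-\xi/2$.

*Return to the actual model.* We have $|x|^2/N\to1$ and $|t[l]|^2/M[l]\to1$ in probability. A fixed number of coordinates of a uniform vector on the sphere of radius $\sqrt n$ in $\mathbb R^n$ converge in total variation to independent standard Gaussians [28]. Thus any two blocks converge in total variation to their ideal law, uniformly over the pair. By Chebyshev's inequality, averages of uniformly bounded block functionals differ from their ideal expectations by $o(1)$ in probability.

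Apply this to the conditional MMSE, the squared norm, and the size of a block, each multiplied by $1\{|x_B|\le\rho/2\}$. By uniform integrability, this truncation changes the ideal averages arbitrarily little when $\rho$ is large. The normalizing factors tend to one. Hence (a) and (b) hold on events $\mathcal E_N\in\mathcal G$ of probability tending to one.

Given $\mathcal G$, an estimator of degree $D$ belongs to $\mathcal V_{2D}^N$. Theorem 2 gives (5) conditionally on $\mathcal G$. On $\mathcal E_N$, the Cauchy–Schwarz inequality then gives $\mathbb E[|f-x|^2\mid\mathcal G]\ge m(\gamma^\circ)|x|^2$, which implies (4). ∎

## Appendix B: Proof of Theorem 2

Put $\varepsilon=\sqrt{D/N}\ge N^{-1/2}$. Constants $C$ may depend on the fixed parameters, but not on $N$, $D$, $d$, or the block laws. The number $\eta$ is chosen last, so $C\varepsilon$ is as small as required.

Within a port we drop $\alpha$, write $n=N_\alpha$ and $P=I-\theta\theta^{\mathrm T}$, and use a bar for the partner port. Operators act element-wise on arrays. They also act on polynomials whose coefficients depend on $x$, and they never differentiate $x$.

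### A. Preliminaries

Define the operators

$$
\tilde\theta_j=(hn)^{-1/2}(S_j-\partial/\partial S_j)=\theta_j+\nu_j .
$$

Each $\tilde\theta_j$ maps $\mathcal V_d$ into $\mathcal V_{d+1}$. Gaussian integration by parts gives $hn\|\nu\cdot p\|^2=\|p\|^2+\sum_{i,j}\langle\partial_ip_j,\partial_jp_i\rangle$. Hence, if $p$ has degree at most $D+1$ in $S$,

$$
\|\nu\cdot p\|\le C\varepsilon\|p\|. \tag{7}
$$

Thus the overlap $\theta\cdot p$ is close to a polynomial in the data.

For $E=E(u,v)=uv^{\mathrm T}-vu^{\mathrm T}$, let $\mathsf L_EF=\mathsf L(u,v)F$ be the derivative of $F(Oe^{-\tau E})$ at $\tau=0$. Then $[\mathsf L_E,\mathsf L_{E'}]=-\mathsf L_{[E,E']}$, and generators at different ports commute. In coordinates,

$$
\mathsf L_{ij}:=\mathsf L(e_i,e_j)=\sum_\mu(O_{\mu j}\partial_{\mu i}-O_{\mu i}\partial_{\mu j}). \tag{8}
$$

Let $\nabla F=(\mathsf L_{ij}F)_{ij}$, with rows $\nabla_iF$. Define the *Onsager operator* $\Omega$ and the operators $\Gamma_{ik}$ by

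$$
(\Omega p)_i=\frac1n\sum_j\mathsf L_{ji}p_j,\qquad \Gamma_{ik}F=(\Omega\nabla_kF)_i .
$$

All these operators preserve $\mathcal V_d$. The relation $\sum_j[\mathsf L_{ji},\mathsf L_{kj}]=(n-2)\mathsf L_{ki}$ gives

$$
\Gamma_{ik}-\Gamma_{ki}=(1-2/n)\mathsf L_{ki}, \tag{9}
$$

$$
(\Omega^2p)_i-(1-2/n)(\Omega p)_i=n^{-2}\sum_{j,k}\mathsf L_{kj}\mathsf L_{ji}p_k . \tag{10}
$$

The identity $e^{\tau E}O=Oe^{\tau O^{\mathrm T}EO}$ and the product rule give

$$
\bar\nabla F=-O(\nabla F)O^{\mathrm T},\qquad O\Omega O^{\mathrm T}=1-1/n-\bar\Omega . \tag{11}
$$

Let $\mathsf L^\perp_{ij}=\mathsf L(Pe_i,Pe_j)$, and define $\Omega^\perp$ with these generators. They preserve the constraint $O\theta=\bar\theta$ and are therefore skew-adjoint. We have

$$
\mathsf L_{ij}=\mathsf L_{ij}^\perp+\theta_j\mathsf L(e_i,\theta)-\theta_i\mathsf L(e_j,\theta),\qquad
\theta\cdot\Omega p=\frac1n\sum_j\mathsf L(e_j,\theta)p_j, \tag{12}
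$$

$$
\Omega p=\Omega^\perp p+\theta(\theta\cdot\Omega p)-n^{-1}[\nabla(\theta\cdot p)]\theta . \tag{13}
$$

**Lemma 1.** The following hold for functions of degree at most $D$ in $O$.

1. $\|P(\nabla F)P\|\le2\sqrt{nD}\|F\|$, and $\Omega^\perp$ is self-adjoint with norm at most $2$.
2. Let $u_1,\ldots,u_k$ be unit vectors depending on $x$, each lying in one port. Within a port, let them be orthogonal to $\theta$ and to each other. Put $Y_{ij}=n^{-1/2}\mathsf L(u_i,Pe_j)$ and $\mathsf N=-\sum Y_{ij}^2$. With $C_k$ depending only on $k$,

$$
\Big\|\sum Y_{ij}p_{ij}\Big\|^2\le\|Yp\|^2+C_k\|p\|^2,\qquad \|YYF\|\le C_k\|(1+\mathsf N)F\| .
$$

*Proof:* Given $(x,S)$, the orthogonal group of $\theta^\perp$ acts unitarily on these functions. Each irreducible component occurs in some tensor power $(\theta^\perp)^{\otimes q}$ with $q\le D$. There, $-\sum_{i<j}(\mathsf L_{ij}^\perp)^2$ equals $q(n-2)$ plus twice the sum, over pairs of factors, of the swap minus a positive semidefinite contraction. It is thus at most $2nD$.

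This proves the gradient bound, and the same bound holds for the adjoint map. Identity (10) in dimension $n-1$ now gives $\|(\Omega^\perp)^2-(1-3/n)\Omega^\perp\|\le4D/n$. Since $\Omega^\perp$ is self-adjoint, the first claim follows.

For the second claim, write $a=(i,j)$. Skew-adjointness gives

$$
\Big\|\sum_aY_ap_a\Big\|^2=\sum_{a,b}\langle Y_bp_a,Y_ap_b\rangle-\sum_{a,b}\langle p_a,[Y_a,Y_b]p_b\rangle. \tag{14}
$$

The commutators are computed from

$$
[E(u,w),E(u',w')]=(w\cdot u')E(u,w')-(w\cdot w')E(u,u')-(u\cdot u')E(w,w')+(u\cdot w')E(w,u').
$$

In the last sum of (14), the third term produces $\Omega^\perp$. The other three produce forms of norm $O(\sqrt{nD}/n)$. This proves the first inequality. The same formula gives

$$
\sum_{a,b}\|[Y_a,Y_b]F\|^2\le C_k(\|F\|^2+\|YF\|^2).
$$

For $p=YF$, the first sum on the right of (14) is $\|YYF\|^2$ minus half of this quantity. This proves the second inequality. ∎

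Taking $k=1$ and $u_1$ proportional to $Pe_i$ gives

$$
n\|(\Omega^\perp p)_i\|^2\le n^{-1}\sum_j\|\mathsf L^\perp_{ij}p\|^2+C_1\|p\|^2. \tag{15}
$$

### B. The Onsager Operator

**Lemma 2.** For $d\le D+1$, every eigenvalue of $\Omega$ on $\mathcal V_d^n$ is within $(d+1)/n$ of $0$ or of $1$. Call vectors in the two corresponding spectral subspaces *site-like* and *field-like*, respectively. If $f\in\mathcal V_d^n$ is field-like, then $Of$ belongs to $\mathcal V_{d-2}^n$ and is site-like at the partner port.

*Proof:* By (11), the subspace $O^{\mathrm T}\mathcal V_{d-2}^n$ is invariant, and $\Omega$ acts on it as $1-1/n-\bar\Omega$.

By (8), modulo this subspace we have $\Omega p=-Jp/n$, where $(Jp)_i=\sum_{\mu,j}O_{\mu j}\partial_{\mu i}p_j$ acts on formal polynomials. The operator $J$ maps a monomial vector to a sum of at most $d$ monomial vectors of the same degree. Its spectral radius is therefore at most $d$.

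The first claim follows by induction on $d$. The quotient has no eigenvalue near $1$, which gives the second. ∎

Let $\Pi_{\mathrm f}$ be the spectral projection onto the field-like vectors. *Pinning* a block means replacing its law by a point mass with the prescribed norms. We prove the following statement for $d=-1,\ldots,D$.

> **H$(d)$:** In every model obtained by pinning at most $2(D-d)$ blocks, every site-like $p\in\mathcal V_d^{N_\alpha}$ satisfies $\|\theta\cdot p\|^2\le\kappa_{\bar\alpha}\|Pp\|^2$.

H$(-1)$ is trivial. Assume H$(d-1)$. Until Section E of this appendix, consider a model with at most $2(D-d)+1$ pinned blocks.

Let $f\in\mathcal V_d^n$ be field-like. Let $Z$ be a matrix whose rows are such vectors and are indexed by any port. Then

$$
\|\theta\cdot f\|\le\sqrt\kappa\|Pf\|,\qquad \|PZ\theta\|\le\sqrt\kappa\|PZP\|+C\varepsilon\|Z\|, \tag{16}
$$

where the left factor $P$ belongs to the port indexing the rows.

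The first bound follows from Lemma 2 and H$(d-1)$. For the second, condition on the block containing the row index $k$. The vector $Z_k-\theta_k\sum_j\tilde\theta_jZ_j$ is then field-like in $\mathcal V_{d+1}^n$, so it obeys the first bound in the model with this additional pin. Sum over $k$ and use (7).

**Lemma 3.** The seminorm $\|\cdot\|$ is a norm on $\mathcal V_d$. On this space,

$$
\|\Omega\|\le C,\qquad\|\nabla F\|\le C\sqrt{nD}\|F\|,\qquad\|\Omega-\Pi_{\mathrm f}\|\le C\varepsilon,
$$

$$
\|\theta\cdot\Omega p\|\le\sqrt\kappa\|\Omega^\perp p\|+C\varepsilon\|p\| . \tag{17}
$$

*Proof:* We use a continuity argument. Define a null model in which the $\theta_\alpha$ are independent and uniform, $O$ is conditionally Haar as before, and $S$ is independent standard Gaussian. In this model $O$ is Haar, and $\|\theta\cdot p\|=n^{-1/2}\|p\|$ for all $p\in\mathcal V_d^n$.

Mix the null model, with weight $\tau\in(0,1]$, into the given model. Lemma 1 holds in the mixture. So does (16), with $C\varepsilon\|f\|$ added to its first bound.

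Let $b(\tau)$ be the largest of $\|\Omega\|$ and $\|\nabla\|/\sqrt{nD}$ over all ports. It is continuous, since the space is finite-dimensional and the mixture norm is nondegenerate. The proof of Lemma 1 gives $b(1)\le2$. Put $b_0=20(1+\max_\alpha\sqrt{\kappa_\alpha})$. We show that $b\le2b_0$ implies $b\le b_0$.

Suppose $b\le2b_0$. By (12) and Lemma 1, $\|\sum_{k,j}\mathsf L_{kj}F_{kj}\|\le Cn\|F\|$ for arrays over $\mathcal V_d$. Hence (10) gives $\|\Omega^2-\Omega\|\le C\varepsilon$. On the circle $|z-1|=1/2$, it follows that

$$
(z-\Omega)^{-1}=\frac{z-1+\Omega}{z(z-1)}+O(\varepsilon).
$$

Integration around the circle gives $\|\Pi_{\mathrm f}-\Omega\|\le C\varepsilon$. Now (13) and (16) give (17), and thus $\|\Omega\|\le2+2\sqrt\kappa+C\varepsilon$.

It remains to bound $t=(\nabla F)\theta$. Since $\theta\cdot t$ vanishes identically, (9) and (13) give

$$
(1-2/n-\Omega^\perp)t=P(\theta\cdot\Omega\nabla_kF)_k .
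$$

Apply (16) to the rows $Z_k=\Pi_{\mathrm f}\nabla_kF$. Up to an error $C\varepsilon\|\nabla F\|$, the matrix $PZP$ is obtained by applying $\Omega^\perp$ to the rows of $P(\nabla F)P$. Therefore

$$
\|(1-2/n-\Omega^\perp)t\|\le(4\sqrt\kappa+C\varepsilon)\sqrt{nD}\|F\| .
$$

The analogous bound holds at the partner port, where $\bar t=-Ot$ on the constraint set. Identity (11) in dimension $n-1$ gives

$$
(1-2/n-\bar\Omega^\perp)\bar t=-O\Omega^\perp t.
$$

Adding the two bounds controls $(1-2/n)\|t\|$. Since $\|\nabla F\|^2=\|P(\nabla F)P\|^2+2\|t\|^2$, we obtain $b\le b_0$.

Thus $b\le b_0$ for all $\tau$, and the stated inequalities pass to the limit $\tau\downarrow0$. If $\|F\|=0$, all iterated derivatives of $F$ vanish almost surely. The constraint set meets every component of the product of orthogonal groups, so analyticity gives $F=0$. ∎

### C. Estimates at One Block

Fix a pinned block $B$ with $|x_B|\le\rho$. An index $i\in B$ carries its port, and $\kappa_i,\gamma_i$ are the values at that port. Put $\mathsf D_i=n^{-1/2}\nabla_i$, $\mathsf D=(\mathsf D_i)_{i\in B}$, and

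$$
\|F\|_1=\|F\|+\|\mathsf DF\|,\qquad\|F\|_2=\|F\|_1+\|\mathsf D\mathsf DF\| .
$$

In each port met by $B$, obtain a unit vector $\vartheta$ from $\theta$ by setting the coordinates in $B$ to zero and normalizing. For $v\in\mathbb C^B$, restricted to that port, define

$$
R(v)=\exp\big(\omega n^{-1/2}E(v,\vartheta)\big).
$$

Here $\omega=1+O(1/N)$ is the deterministic number for which $R(x_B)\vartheta=\theta$. Let $u_i(v)=R(v)e_i$. Define $Y$ and $\mathsf N$ as in Lemma 1, using the vectors $u_i(x_B)$.

**Lemma 4.** For $F\in\mathcal V_d$ and $i,i'\in B$ in the same port,

$$
\|\Gamma_{ii'}F\|\le C\|F\|_2,\qquad n^{-1/2}\|(\Gamma_{ik}F)_k\|+\|(1-\Pi_{\mathrm f})\mathsf D_iF\|\le C\varepsilon\|F\|_1, \tag{18}
$$

$$
\sum_{i\in B}\kappa_i^{-1}\|\theta\cdot\mathsf D_iF\|^2\le\|YF\|^2+C\varepsilon\|F\|_1^2, \tag{19}
$$

$$
C^{-1}\|YF\|\le\|F\|_1\le C(\|F\|+\|YF\|),\qquad\|F\|_2\le C\|(1+\mathsf N)F\| . \tag{20}
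$$

*Proof:* The vectors $u_i=u_i(x_B)$ span the same space as the $Pe_i$, $i\in B$. Thus

$$
P\mathsf D_iF=\sum_{i'}(u_{i'}\cdot e_i)Y_{i'}F-\theta_in^{-1/2}(\nabla F)\theta . \tag{21}
$$

The matrix $(u_{i'}\cdot e_i)$ is $I+O(1/N)$, and the last term has norm at most $C\varepsilon\|F\|$. In particular, $\|YF\|\le C\|F\|_1$.

Equations (13) and (15) now give $\sqrt n\|(\Omega p)_i\|\le C\|p\|_1$. Commuting one generator through $\nabla$ costs at most $C\|\nabla F\|$, so Lemma 3 gives

$$
\|\nabla F\|_1\le C\sqrt{nD}\|F\|_1. \tag{22}
$$

Taking $p=\mathsf D_{i'}F$, and then $p=\nabla_kF$, proves the two bounds on $\Gamma$. By (9),

$$
(\Omega-1+2/n)\mathsf D_iF=n^{-1/2}(\Gamma_{ik}F)_k.
$$

Together with Lemma 3, this completes (18).

Thus $\mathsf D_iF$ is nearly field-like, and (16) gives

$$
\|\theta\cdot\mathsf D_iF\|\le\sqrt{\kappa_i}\|P\mathsf D_iF\|+C\varepsilon\|F\|_1.
$$

With (21), this proves (19) and the upper bound on $\|F\|_1$.

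For the second-order bound, let $i,i'\in B$ be arbitrary, and let $H^{ii'}$ have rows $\mathsf D_{i'}(\mathsf D_iF)_j$. By (18), these rows are field-like up to a total error $C\varepsilon\|F\|_2$. Hence (16) gives

$$
\|H\theta\|\le C\|HP\|+C\varepsilon\|F\|_2,\qquad\|PH\theta\|\le C\|PHP\|+C\varepsilon\|F\|_2 .
$$

The commutator formula gives $\|(H^{ii'})^{\mathrm T}-H^{i'i}\|\le C\|F\|_1$, so $\theta^{\mathrm T}HP$ is controlled as well. Therefore

$$
\|F\|_2\le C\sum_{i,i'}\|PH^{ii'}P\|+C\|F\|_1+C\varepsilon\|F\|_2 .
$$

Apply (21) to the outer derivative and then to the inner one, using (22). This yields $\|PHP\|\le C\|YYF\|+C\|F\|_1$. Lemma 1 completes the proof. ∎

### D. Comparison with a Gaussian Channel

Put $O_0=OR(x_B)$ at every port met by $B$, and define the entire function

$$
\hat F(v)=F(O_0R(v)^{\mathrm T},S),\qquad \hat F(x_B)=F .
$$

Given $x$, the matrix $O_0$ is Haar conditioned on $O_0\vartheta=\bar\theta$. Neither this law nor the expression of $\mathsf N$ in the variable $O_0$ involves $x_B$. From now on, $\partial_i=\partial/\partial v_i$.

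Fix $r>0$, to be chosen in Section E. For independent circular complex Gaussians $\zeta_i$ of variance $1/\gamma_i$, define

$$
\|\varphi\|_{x_B,r}^2=\mathbb E_\zeta\Big[\|\varphi(x_B+\zeta)\|^2\,1\Big\{\sum_i\gamma_i|\zeta_i|^2\le r\Big\}\Big],\qquad \mathsf K=(v-x_B)\cdot\partial .
$$

Homogeneous polynomials in $v-x_B$ of different degrees are orthogonal in this norm. Thus $\mathsf K$, which multiplies each by its degree, is self-adjoint and nonnegative. The truncation multiplies the squared norm in degree $q$ by a factor that is at most one and decreases in $q$. Consequently, in this norm,

$$
\|\varphi\|^2\le\|\varphi(x_B)\|^2+\langle\varphi,\mathsf K\varphi\rangle,\qquad
\langle\varphi,\mathsf K\varphi\rangle\le\sum_i\gamma_i^{-1}\|\partial_i\varphi\|^2 . \tag{23}
$$

A *remainder of order $k$*, written $\mathrm{Rem}_k$, is a sum of boundedly many terms $g(v)\,\mathsf C\hat W(v)$ with the following properties:

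- $W$ is an array over $\mathcal V_d$ with $\|W\|\le C\varepsilon\|F\|_k$;
- $g$ is analytic, and $g$ and $\partial g$ are bounded by $C$ on the ball above;
- $\mathsf C$ contracts the indices of the array with unit vectors depending on $x$, or with $\nu/\varepsilon$.

By (7), $\mathsf C$ is bounded. It commutes with $\partial$ and with functions of $\mathsf N$.

Define

$$
\tilde{\mathsf T}_iF=\tilde\theta_{\bar\alpha}\cdot(O\Pi_{\mathrm f}\mathsf D_iF),\qquad
\tilde{\mathsf N}F=\sum_{i\in B}\big(\Gamma_{ii}F-x_i\tilde{\mathsf T}_iF+\tilde\theta_\alpha\cdot\tilde{\mathsf T}_i\mathsf D_iF\big),
$$

where $\alpha$ is the port of $i$. By Lemma 2, $\tilde{\mathsf T}_i$ maps $\mathcal V_d$ into $\mathcal V_{d-1}$. Since $x_B$ is pinned, $\tilde{\mathsf N}$ maps $\mathcal V_d$ into itself.

**Lemma 5.** For $F\in\mathcal V_d$,

$$
\partial_i\hat F=\widehat{\tilde{\mathsf T}_iF}+\mathrm{Rem}_1,\qquad
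\widehat{\tilde{\mathsf N}F}=(\mathsf N+\mathsf K)\hat F+\mathrm{Rem}_2 . \tag{24}
$$

*Proof:* Put $\mathsf T_i=\vartheta\cdot\mathsf D_i$. We have $(\partial_iR)R^{-1}=n^{-1/2}E(e_i,\vartheta)+O(1/N)$, where the error is a skew matrix on the span of $\vartheta$ and $\{e_{i'}\}_{i'\in B}$. Hence $\partial_i\hat F-\widehat{\mathsf T_iF}$ is a contraction of $\widehat{\mathsf DF}$ with coefficients $O(N^{-1/2})$.

Let $\theta(v)=R(v)\vartheta=\vartheta+O(N^{-1/2})$. At the point $O=O_0R(v)^{\mathrm T}$ we have $O^{\mathrm T}\bar\theta=\theta(v)$. By (18) and (7), the following expressions therefore agree up to $\mathrm{Rem}_1$:

$$
\mathsf T_iF,\qquad\theta(v)\cdot\Pi_{\mathrm f}\mathsf D_iF=\bar\theta\cdot O\Pi_{\mathrm f}\mathsf D_iF,\qquad\tilde{\mathsf T}_iF .
$$

This proves the first identity. Applying it to the array $\mathsf D_iF$ shows that $\mathsf T_i^2F$ and $\tilde\theta\cdot\tilde{\mathsf T}_i\mathsf D_iF$ agree up to $\mathrm{Rem}_2$.

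Extend $\Gamma_{ik}$ bilinearly to $\Gamma(u,u')$. Conjugating the generators by $R(v)$ shows that $\mathsf N\hat F(v)$ is the value at $O_0R(v)^{\mathrm T}$ of

$$
\sum_{i\in B}\big[\Gamma(u_i(v),u_i(v))+n^{-1}\mathsf L(u_i(v),\theta(v))^2\big]F .
$$

The second term in the bracket gives $\mathsf T_i^2F+\mathrm{Rem}_2$. In the first, substitute

$$
u_i(v)=e_i+\sum_{i'\in B}O(1/N)e_{i'}-n^{-1/2}(v_i+O(1/N))\vartheta .
$$

By (18), $N^{-1}\Gamma_{ii'}F$ and $n^{-1/2}\Gamma(e_i,\vartheta)F$ are remainders. So is $n^{-1}\Gamma(\vartheta,\vartheta)F$, because $\|(\Gamma_{jk}F)_{jk}\|\le C\sqrt{nD}\|F\|$. By (9),

$$
n^{-1/2}\Gamma(\vartheta,e_i)=n^{-1/2}\Gamma(e_i,\vartheta)+(1-2/n)\mathsf T_i .
$$

The whole sum is therefore $\sum_i(\Gamma_{ii}-v_i\mathsf T_i+\mathsf T_i^2)F+\mathrm{Rem}_2$. Comparison with the definition of $\tilde{\mathsf N}$ proves the second identity. ∎

Let $\Pi_0$ be the spectral projection of $\mathsf N$ onto $[0,\varepsilon]$.

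**Lemma 6.** For $F\in\mathcal V_d$,

$$
\|\Pi_0\hat F\|_{x_B,r}\le(1+C\varepsilon)\|F\|,\qquad\|(1+\mathsf N)^{-1/2}\partial\hat F(x_B)\|\le C\|F\| . \tag{25}
$$

*Proof:* Evaluating (24) at $v=x_B$ and using (20) gives

$$
\|(\tilde{\mathsf N}-\mathsf N)G\|\le C\varepsilon\|(1+\mathsf N)G\|.
$$

For every $\lambda\ge1$, it follows that $\|(\lambda+\mathsf N)G\|\le2\|(\lambda+\tilde{\mathsf N})G\|$. Thus $\lambda+\tilde{\mathsf N}$ is invertible on $\mathcal V_d$.

*Second inequality.* Let $\beta$ be its best constant, which is finite by Lemma 3. Write $F=(1+\tilde{\mathsf N})G$, so that $\|G\|_2\le C\|F\|$. Differentiating (24) at $x_B$ gives

$$
\partial\hat F=(2+\mathsf N)\partial\hat G+\partial\,\mathrm{Rem}_2.
$$

Since $\partial\hat G(x_B)$ is a bounded contraction of $\mathsf DG$, (20) gives $\|(1+\mathsf N)^{1/2}\partial\hat G\|\le C\|G\|_2$. Hence $\beta\le C+C\varepsilon(1+\beta)$, and so $\beta\le C$.

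*First inequality.* Write $\Psi F=\Pi_0\hat F$, measured in the norm $\|\cdot\|_{x_B,r}$. Let $\ell$ be the operator norm of $\Psi$; we may assume $\ell>0$. The image of a $\mathrm{Rem}_k$ under $\Pi_0$ has norm at most $C\varepsilon\ell\|F\|_k$. For $G=\lambda(\lambda+\tilde{\mathsf N})^{-1}F$, (20) and (24) give $\|G\|_1\le C\sqrt\lambda\|F\|$ and

$$
\|F-(1+\mathsf N/\lambda)G\|\le C\varepsilon\|F\|,\qquad
\|\Psi F-(1+\mathsf K/\lambda)\Psi G\|\le C\varepsilon\ell\|F\| . \tag{26}
$$

These constants do not depend on $\lambda$.

Choose $F$ with $\|F\|=1$ and $\|\Psi F\|=\ell$. Since $v-x_B$ is bounded, $\|\mathsf K\Psi G\|\le C\|\partial\Psi G\|\le C\ell\sqrt\lambda$. By (26),

$$
1\le\|G\|+C\lambda^{-1/2}+C\varepsilon.
$$

Fix a constant $\lambda$ large enough that $\|G\|\ge1/2$.

The maximizer satisfies $\langle\Psi F,\Psi H\rangle=\ell^2\langle F,H\rangle$ for all $H\in\mathcal V_d$. Take first $H=\lambda(\lambda+\tilde{\mathsf N})^{-1}G$, and then $H=G$. By (26) and the self-adjointness of $\mathsf N$ and $\mathsf K$,

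$$
\|\Psi G\|^2=\ell^2(\|G\|^2+O(\varepsilon)),\qquad
\langle\Psi G,\mathsf K\Psi G\rangle=\ell^2(\|YG\|^2+O(\varepsilon)). \tag{27}
$$

On the other hand, (23), (24), and (19) give

$$
\langle\Psi G,\mathsf K\Psi G\rangle\le\ell^2\Big(\max_i\frac{\kappa_i}{\gamma_i}\,\|YG\|^2+C\varepsilon\Big).
$$

Since $\kappa_i<\gamma_i$, we conclude that $\|YG\|^2\le C\varepsilon$. The first inequality in (23) and (27) now give

$$
\ell^2\|G\|^2\le\|G\|^2+C\varepsilon\ell^2.
$$

As $\|G\|\ge1/2$, this proves $\ell\le1+C\varepsilon$. ∎

### E. The Induction Step

The next lemma converts (25) into an estimation bound. The constant $c$ takes one of finitely many values, specified below.

**Lemma 7.** For every $\varsigma>0$ there is $r$ with the following property. Let $X$ be any random vector in $\mathbb R^k$, $k\le K$, with $|X|\le\rho$. Let $\Xi_j=X_j+G_j/\sqrt{\gamma_j}$ with independent standard Gaussian $G_j$, and let $\chi_i=X_i-c\gamma_i(\Xi_i-X_i)$. Then every entire scalar function $\varphi$ satisfies

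$$
|\mathbb E[X_i\varphi(X)-c\,\partial_i\varphi(X)]|\le(\|\mathbb E[\chi_i\mid\Xi]\|+\varsigma)\,(\mathbb E\|\varphi\|_{X,r}^2)^{1/2}.
$$

*Proof:* First take $r=\infty$ and $\varsigma=0$. In multi-index notation,

$$
\|\varphi\|_{x,\infty}^2=\sum_q\frac{|\partial^q\varphi(x)|^2}{\gamma^qq!}.
$$

If this is finite, Hermite expansion gives a function $\psi$ whose Gaussian convolution is $\varphi$ and for which $\mathbb E[|\psi(\Xi)|^2\mid X=x]=\|\varphi\|_{x,\infty}^2$. The function $\psi$ does not depend on $x$, because Gaussian convolution is injective. Integration by parts turns the left-hand side of the claim into $|\mathbb E[\chi_i\psi(\Xi)]|$, and the Cauchy–Schwarz inequality applies.

Now suppose the lemma fails along a sequence $r\to\infty$. Normalize $\mathbb E\|\varphi\|_{X,r}^2=1$. For each $r$, some $|x|\le\rho$ has $\|\varphi\|_{x,r}\le1$, so the functions $\varphi$ are locally uniformly bounded. Pass to a subsequence along which they converge locally uniformly and the laws of $X$ converge weakly.

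The left-hand side converges. So does $\|\mathbb E[\chi_i\mid\Xi]\|$, since $X$ is bounded and the noise is Gaussian. The limit satisfies $\mathbb E\|\varphi\|^2_{X,\infty}\le1$ by monotone convergence. This contradicts the case $r=\infty$. ∎

Consider now a model with at most $2(D-d)$ pinned blocks. Fix a port $\alpha$ and $p\in\mathcal V_d^n$, and put $a=\theta\cdot p$. By (12),

$$
\langle a,\theta\cdot p-c\,\theta\cdot\Omega p\rangle=n^{-1/2}\sum_i\langle a,x_ip_i-c\,\theta\cdot\mathsf D_ip_i\rangle . \tag{28}
$$

Call a block *light* if it is not heavy. Lemma 6 applies to each light block conditionally on $x_B$.

**Removing a block from $a$.** For a light block $B$, regard $a$ as a function of $(x,S,O_0)$. Let $\mathbb E_B$ integrate out $(x_B,S_B)$ with the other variables fixed, and put $a^B=\Pi_0\mathbb E_Ba$. Write $\mathsf N_B$ for the operator $\mathsf N$ of this block. We claim that

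$$
\sum_{B\text{ light}}\|(1+\mathsf N_B)^{1/2}(a-a^B)\|^2\le C\varepsilon N\|a\|^2 . \tag{29}
$$

In each port, let $P_B$ project onto the span of the $u_i(x_B)$. For $w\perp\theta$ we have $|P_Bw|^2\le|w_B|^2/(1-|\theta_B|^2)$, so $\sum_BP_B\preceq2I$. Lemma 1 then gives

$$
\sum_B\|\mathsf N_B^{1/2}a\|^2\le CD\|a\|^2,\qquad \sum_B\|(1-\Pi_0)a\|^2\le CD\varepsilon^{-1}\|a\|^2.
$$

Since $D/\varepsilon=\varepsilon N$ and $\mathbb E_B$ commutes with $\mathsf N_B$, it remains to show that $\sum_B\|a-\mathbb E_Ba\|^2\le CD\|a\|^2$.

For each block and port, choose measurably an orthogonal matrix that maps a fixed vector to the corresponding part of $x_B$. Collect these into block-diagonal matrices $W_\beta$. Then $O_\beta=W_{\bar\beta}O'_\beta W_\beta^{\mathrm T}$, with $O'$ independent of $(x,S)$.

At fixed $O'$, the function $a$ is a sum of terms that each involve at most $D+1$ of the independent pairs $(x_B,S_B)$. By the Efron–Stein decomposition, the mean squared changes caused by resampling one pair sum to at most $2(D+1)\|a\|^2$.

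Such a resampling replaces $O$ by $OW^{\mathrm T}$, where $W$ acts within the block and maps $x_B$ to its new value. Resampling at fixed $O_0$ instead gives $OQ_BW^{\mathrm T}$, where $Q_B=R(x_B)WR(x_B)^{\mathrm T}$. The matrix $Q_B$ acts only on the range of $P_B$, so it preserves the conditional law of $O$. For $w\in(\theta^\perp)^{\otimes q}$,

$$
|w-Q_B^{\otimes q}w|^2\le4\sum_{j=1}^q|P_B^{(j)}w|^2 ,
$$

where $P_B^{(j)}$ acts on the $j$th factor. Passing to tensor powers as in Lemma 1, the squared changes caused by the $Q_B$ also sum to at most $CD\|a\|^2$. This proves (29).

**Light blocks.** For $i\in B$, the difference between $\theta\cdot\mathsf D_ip_i$ and $\partial_i\hat p_i(x_B)$ has norm at most $CN^{-1/2}\|p_i\|_1\le C\varepsilon\|p_i\|$. Make this replacement in (28), and then replace $a$ by $a^B$. By (29) and the second inequality in (25), the total error is at most $C\sqrt\varepsilon\|a\|\|p\|$.

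Define $\varphi_i(v)=\mathbb E[a^B\hat p_i(v)\mid S_B]$. Neither $a^B$ nor $\hat p_i(v)$ involves $x_B$ explicitly, so the $i$th summand has become

$$
\mathbb E[x_i\varphi_i(x_B)-c\,\partial_i\varphi_i(x_B)].
$$

Since $a^B=\Pi_0a^B$ is independent of $(x_B,S_B)$, the first inequality in (25) gives

$$
(\mathbb E\|\varphi_i\|_{x_B,r}^2)^{1/2}\le(1+C\varepsilon)\|a\|\|p_i\| .
$$

Apply Lemma 7 conditionally on $S_B$. The pair $(\Xi,S_B)$ is equivalent to a Gaussian channel with SNRs $\gamma+h\mathbf 1$. Since $\chi_i=(1+c\gamma_\alpha)x_i-c\gamma_\alpha\Xi_i$, summing over all coordinates of the port gives

$$
\frac1n\sum_i\|\mathbb E[\chi_i\mid\Xi,S]\|^2=1+c^2\gamma_\alpha-(1+c\gamma_\alpha)^2\mu_\alpha ,
$$

where $\mu_\alpha$ is computed in the current model. By (a) and (b), pinning leaves $\mu_\alpha\ge\underline m_\alpha-\varsigma-C\varepsilon^2$.

**Heavy blocks.** Let $p'$ be the restriction of $p$ to the heavy coordinates. By (b), $\|\theta\cdot p'\|\le\sqrt\varsigma\|p\|$. Summing (15) over the heavy coordinates and taking adjoints gives

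$$
\|\Omega^\perp p'\|^2\le(4D/n+C_1\varsigma)\|p\|^2.
$$

By (17), this bounds $\theta\cdot\Omega p'$.

**Conclusion.** Collect these estimates and apply the Cauchy–Schwarz inequality over $i$. With $B(c)=1+c^2\gamma_\alpha-(1+c\gamma_\alpha)^2\underline m_\alpha$,

$$
|\langle a,\theta\cdot p-c\,\theta\cdot\Omega p\rangle|\le\big(\sqrt{B(c)}+C'\sqrt\varsigma+C\sqrt\varepsilon\big)\|a\|\|p\| . \tag{30}
$$

The constant $C'$ depends only on $\kappa$, $\gamma$, and $c$. Thus $\varsigma$ can be chosen before $h$, $K$, and $\rho$.

Take $c=\underline m_\alpha/(1-\gamma_\alpha\underline m_\alpha)$. Then $B(c)=1-c$, and (6) says exactly that

$$
B(c)<\frac{\kappa_{\bar\alpha}}{1+\kappa_{\bar\alpha}} .
$$

If $p$ is site-like, Lemma 3 gives $\|\Omega p\|\le C\varepsilon\|p\|$. For small $\varsigma$ and $\eta$, (30) therefore implies

$$
\|\theta\cdot p\|^2\le\frac{\kappa_{\bar\alpha}}{1+\kappa_{\bar\alpha}}\|p\|^2,
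$$

which is H$(d)$. The strict inequality (6) absorbs the errors at each step, so they do not accumulate in $d$.

Finally, take $d=D$ and $c=0$ in (30). For every $p\in\mathcal V_D^n$ we obtain $\|\theta\cdot p\|^2\le(1-\underline m_\alpha+\xi)\|p\|^2$. ∎

## References

[1] D. L. Donoho, A. Maleki, and A. Montanari, "Message-passing algorithms for compressed sensing," *Proc. Nat. Acad. Sci.*, vol. 106, 2009.

[2] M. Bayati and A. Montanari, "The dynamics of message passing on dense graphs, with applications to compressed sensing," *IEEE Trans. Inf. Theory*, vol. 57, 2011.

[3] S. Rangan, "Generalized approximate message passing for estimation with random linear mixing," in *Proc. IEEE ISIT*, 2011.

[4] K. Takeuchi, "Decentralized generalized approximate message-passing for tree-structured networks," arXiv:2311.01032.

[5] J. Ma and L. Ping, "Orthogonal AMP," *IEEE Access*, vol. 5, 2017.

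[6] S. Rangan, P. Schniter, and A. K. Fletcher, "Vector approximate message passing," *IEEE Trans. Inf. Theory*, vol. 65, 2019.

[7] K. Takeuchi, "Rigorous dynamics of expectation-propagation-based signal recovery from unitarily invariant measurements," *IEEE Trans. Inf. Theory*, vol. 66, 2020.

[8] P. Pandit, M. Sahraee-Ardakan, S. Rangan, P. Schniter, and A. K. Fletcher, "Inference with deep generative priors in high dimensions," *IEEE J. Sel. Areas Inf. Theory*, vol. 1, 2020.

[9] Y. Zhang, H. C. Ji, R. Venkataramanan, and M. Mondelli, "Optimal estimation in orthogonally invariant generalized linear models: Spectral initialization and approximate message passing," arXiv:2602.09240.

[10] J. Barbier, F. Krzakala, N. Macris, L. Miolane, and L. Zdeborová, "Optimal errors and phase transitions in high-dimensional generalized linear models," *Proc. Nat. Acad. Sci.*, vol. 116, 2019.

[11] D. Gamarnik, C. Moore, and L. Zdeborová, "Disordered systems insights on computational hardness," arXiv:2210.08312.

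[12] T. Schramm and A. S. Wein, "Computational barriers to estimation from low-degree polynomials," *Ann. Statist.*, vol. 50, 2022.

[13] A. S. Wein, "Computational complexity of statistics: New insights from low-degree polynomials," arXiv:2506.10748.

[14] A. Montanari and A. S. Wein, "Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation," *Probab. Theory Relat. Fields*, pp. 181–233, 2025.

[15] Y. Sohn and A. S. Wein, "Sharp phase transitions in estimation with low-degree polynomials," in *Proc. ACM STOC*, 2025.

[16] Z. Li, "Almost sharp equivalence between approximate message passing and low-degree polynomials," arXiv:2609.06988.

[17] D. Fu, C. Jones, Y. Sohn, and A. S. Wein, "Degree-$o(n)$ optimality of approximate message passing," arXiv:2611.35830.

[18] M. Celentano, A. Montanari, and Y. Wu, "The estimation error of general first order methods," in *Proc. COLT*, 2020.

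[19] K. Takeuchi, "On the convergence of orthogonal/vector AMP: Long-memory message-passing strategy," *IEEE Trans. Inf. Theory*, vol. 68, 2022.

[20] R. Dudeja, S. Liu, and J. Ma, "Optimality of approximate message passing algorithms for spiked matrix models with rotationally invariant noise," preprint, 2024.

[21] B. Tan, A. Yang, and C. Rush, "Spectral dependence of convex regularization: Fundamental limits under right-rotationally invariant designs," arXiv:2608.07432.

[22] M. Nazarov, "Young's orthogonal form for Brauer's centralizer algebra," *J. Algebra*, vol. 182, 1996.

[23] A. Bhattacharyya, "On some analogues of the amount of information and their use in statistical estimation," *Sankhyā*, vol. 8, 1946.

[24] V. Bargmann, "On a Hilbert space of analytic functions and an associated integral transform, Part I," *Commun. Pure Appl. Math.*, vol. 14, 1961.

[25] A. Montanari, "Estimating random variables from random sparse observations," *Eur. Trans. Telecommun.*, vol. 19, 2008.

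[26] D. Guo, S. Shamai, and S. Verdú, "Mutual information and minimum mean-square error in Gaussian channels," *IEEE Trans. Inf. Theory*, vol. 51, 2005.

[27] D. Guo, Y. Wu, S. Shamai, and S. Verdú, "Estimation in Gaussian noise: Properties of the minimum mean-square error," *IEEE Trans. Inf. Theory*, vol. 57, 2011.

[28] P. Diaconis and D. Freedman, "A dozen de Finetti-style results in search of a theory," *Ann. Inst. H. Poincaré Probab. Statist.*, vol. 23, 1987.
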